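\documentclass[11pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usetikzlibrary{arrows.meta}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Cb}{\mathcal C_2}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Homeo}{\operatorname{Homeo}}

\title{Torsion-free simple groups inside Thompson's group $T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Thompson's group $T$ contains an infinite torsion-free simple
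group of type $F_\infty$. In particular, there is an infinite finitely
presented torsion-free simple group which acts faithfully on the circle by
$C^\infty$ diffeomorphisms and has context-free co-word problem. We also prove
that $T$ contains an infinite finitely generated left-orderable simple group,
namely the derived subgroup of the group accepted by an explicit tree-automaton
with five states.

Both groups are built in coordinates of their own and are then conjugated into
$T$ by a finite transducer, a tool which Golan also used to study copies
of Higman--Thompson groups inside one another. For the first group, the
transducer walks around a tree whose edges are colored so that it has no
symmetries. The coloring excludes torsion. The rules for subdividing edges are
chosen so that, nevertheless, there are only two branches up to equivalence.
\end{abstract}

\section{Introduction}

Recall that Thompson's group $T$ consists of the orientation-preserving
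piecewise-linear homeomorphisms of $\R/\Z$ which preserve the dyadic points,
break only at dyadic points, and have slopes in $2^{\Z}$. It lies between
Thompson's groups $F$ and $V$. The groups $T$ and $V$ were the first known
infinite finitely presented simple groups (see \cite{CFP}), and both have
elements of every finite order. The subgroup $[F,F]$ is simple and
torsion-free, but it is not finitely generated.

Infinite finitely presented simple groups without torsion were found some
thirty years later by Burger and Mozes \cite{BM}, among lattices in products of
trees. Left-orderable examples came later still. Hyde and Lodha \cite{HL1}
constructed finitely generated left-orderable simple groups, solving
Problem~16.50 of the Kourovka notebook, and Matte Bon and Triestino \cite{MBT}
generalized their construction. These groups are not finitely presented. In
\cite{HL2}, Hyde and Lodha observed that the Thompson-like infinite finitely
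presented simple groups known at the time all have torsion, and they
constructed left-orderable simple groups of type $F_\infty$.

The groups of \cite{HL2} act on the circle piecewise linearly, but their slopes
involve two multiplicatively independent numbers. Independent slopes can take a
group out of $V$: Hyde, Skipper and Zaremsky \cite{HSZ} proved that Stein's
group $F_{2,3}$ does not embed in $V$. The finitely generated subgroups of $V$
have recently been characterized by means of context-free actions \cite{BDPR},
but we know of no embedding into $V$ of any of the finitely generated
torsion-free simple groups above. This leaves the following problem, both parts
of which have, to our knowledge, been open.

\begin{problem}\label{prob:main}
Does Thompson's group $T$, or at least $V$, contain
\begin{enumerate}[label=\textup{(\alph*)}]
\item an infinite finitely presented torsion-free simple group?
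\item an infinite finitely generated left-orderable simple group?
\end{enumerate}
\end{problem}

We answer both questions affirmatively, already for $T$. Our main result
concerns part~(a).

\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:main-intro}
Thompson's group $T$ has an infinite subgroup which is simple, torsion-free and
of type $F_\infty$.
\end{theorem}

Ghys and Sergiescu \cite{GhS} conjugated $T$ into the group of $C^\infty$
diffeomorphisms of the circle. Lehnert and Schweitzer \cite{LS} proved that $V$
has context-free co-word problem, and this property passes to finitely
generated subgroups \cite{HRRT}. Hence Theorem~\ref{thm:main-intro} has the
following consequence.

\begin{corollary}
There is an infinite finitely presented torsion-free simple group of $C^\infty$
diffeomorphisms of the circle whose co-word problem is context-free.
\end{corollary}

Part (b) is answered by a second group.

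\begin{theorem}[see Theorem~\ref{thm:LO}]\label{thm:LO-intro}
Let $H\le T$ be the group accepted by the tree-automaton with initial state $a$
and transition table
\[
\begin{array}{c|ccccc}
  & a   & a_1 & b   & b_1 & b_2\\ \hline
0 & a   & b   & a   & b   & b\\
1 & a_1 & a   & b_1 & b_2 & a_1
\end{array}
\]
Then $[H,H]$ is finitely generated, simple and left-orderable, and it has
infinite commutator width.
\end{theorem}

Let us describe the proofs and their relation to earlier work.

In the method of Golan \cite{Go1}, a finite
transducer serves as a change of coordinates between Higman--Thompson groups.
The conjugated group is read off an automaton, which is obtained by pasting
together the prefix trees of the outputs of the transducer. Golan begins with a
known group and uses the method to locate copies of it. We begin with the
combinatorics instead. We choose subdivision rules which exclude torsion, and
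let a transducer place the resulting group in $T$
(Proposition~\ref{prop:transducer}).

For Theorem~\ref{thm:LO-intro}, the rules subdivide arcs of a circle and
preserve an integer weight. The whole circle has weight $1$, and this selects a
preferred lift of every element to the line. Hyde and Lodha \cite{HL2} select
lifts by a condition on slopes, which our weight replaces. The weight also
creates infinitely many classes of arcs, and our argument gives only finite
generation in this case.

For Theorem~\ref{thm:main-intro}, the rules subdivide the edges of a tree, and
the transducer reads both sides of every edge. We use the rearrangement groups
of Belk and Forrest \cite{BF}. Such groups have been constructed for several
tree-like fractals \cite{BF,Ta,PT}, but there the branches at a vertex may be
permuted, which creates torsion. We forbid all such permutations, as in the
kaleidoscopic groups of Duchesne, Monod and Wesolek \cite{DMW} with trivial
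local group. A path can then cross a trivalent vertex in six distinguishable
ways, and one might expect the sequence of crossings to be an invariant of the
path. The main point of the construction is a choice of rules under which this
information is lost (Lemma~\ref{lem:homogeneity}). This plays the part that
synchronization plays in \cite{Go1}.

The remaining tools are adaptations of known ones. Simplicity follows from the
commutator argument of Higman and Epstein \cite{Hi,Ep}. For finiteness
properties we use cube complexes in the manner of Farley \cite{Fa} and Belk and
Forrest \cite{BF}. The defining rules need not provide enough cubes, so we add
redundant moves and pass to a retract. This device comes from the work of Guba
and Sapir \cite{GuS} on complexes with finitely many homotopy classes of paths;
see \cite{Go2} for its consequences for closed subgroups of $F$. We pass to the
derived subgroup by means of ascending HNN extensions and Brown's criterion,
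following the plan of \cite{HL2}.

\subsection*{Towards a common strengthening}

We do not prove that the group of Theorem~\ref{thm:main-intro} is
left-orderable, nor that the group of Theorem~\ref{thm:LO-intro} is finitely
presented. Thus the following remains open.

\begin{problem}
Does $T$ contain an infinite finitely presented left-orderable simple group?
\end{problem}

\subsection*{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and recalls replacement systems and
finiteness properties. Section~\ref{sec:transducer} constructs the conjugating
transducers. Section~\ref{sec:criteria} gives criteria for simplicity and for
type $F_k$. Theorem~\ref{thm:LO-intro} is proved in Section~\ref{sec:LO}, and
Theorem~\ref{thm:main-intro} in Section~\ref{sec:tree}.

\section{Preliminaries}\label{sec:prelim}

Maps are composed from left to right. We write $g^h=h^{-1}gh$,
$[g,h]=g^{-1}g^h$ and $G'=[G,G]$. If $G$ acts on a space $C$ and
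$B\subseteq C$, then $G_B$ is the subgroup which fixes $C\setminus B$
pointwise. Thus $(G_B)^h=G_{h(B)}$.

\subsection{The group $T$ and tree-automata}

Let $\Cb=\{0,1\}^{\mathbb N}$. Given finite complete binary prefix codes
$x_1<\dots<x_k$ and $y_1<\dots<y_k$ and an integer $j$, the formula
\[
        x_i\eta\longmapsto y_{i+j}\eta
        \qquad(\eta\in\Cb,\ \text{indices modulo }k)
\]
defines a homeomorphism of $\Cb$. Through binary expansions, these
homeomorphisms are exactly the elements of $T$. The pairs $x_i\to y_{i+j}$ are
the \emph{branch pairs} of this diagram of the element.

A \emph{tree-automaton} is a finite set of states with an initial state and a
transition from every state for each of the letters $0,1$. It \emph{accepts}
$g\in T$ if $g$ has a diagram in which the two words of every branch pair lead
from the initial state to the same state.

\subsection{Replacement systems}

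The following definitions are the colored version of those in \cite{BF}. Fix a
finite set of colors. By a \emph{graph} we mean a finite connected directed
graph with at least one edge, whose edges are colored, together with an ordered
and possibly empty list of distinct \emph{boundary vertices}. Loops are
allowed. Isomorphisms preserve directions, colors and the boundary list. The
number of edges of $Y$ is denoted $|Y|$.

A \emph{replacement system} assigns to each color $c$ a graph $R_c$ with
$|R_c|\ge2$ and with two boundary vertices $\iota,\tau$. To \emph{expand} an
edge of color $c$ is to replace it by a copy of $R_c$, with $\iota$ and $\tau$
placed at its initial and terminal vertex. An \emph{expansion} of a graph $X$
is the result of finitely many such steps. Finitely many expansions of $X$ have
a least common expansion.

A \emph{cell} of $X$ is an edge of an expansion. It has an address
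$e_0e_1\cdots e_k$, where $e_0$ is an edge of $X$ and $e_{i+1}$ is an edge of
$R_c$, with $c$ the color of $e_i$. The infinite addresses form a Cantor space
$C(X)$. We identify a cell with the clopen set of the infinite addresses which
extend it. Distinct cells give distinct sets, since $|R_c|\ge2$.

An isomorphism $\phi\colon X_1\to Y_1$ between expansions of $X$ and $Y$
\emph{represents} the homeomorphism
\[
        C(X)\longrightarrow C(Y),\qquad e\omega\longmapsto\phi(e)\omega
        \quad(e\text{ an edge of }X_1).
\]
Such a homeomorphism is a \emph{rearrangement} $X\to Y$. It has a unique
representative on each expansion of $X_1$. Hence rearrangements form a
groupoid, and they act on the vertices of expansions. We write $X\sim Y$ if
there is a rearrangement $X\to Y$, and $G(X)$ for the group of rearrangements
$X\to X$. A graph is identified with any of its expansions by a
\emph{canonical} rearrangement.

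Rearrangements can be \emph{glued}: if $Y$ is assembled from graphs $Y_i$ by
identifying boundary vertices, then rearrangements $Y_i\to Z_i$ combine to a
rearrangement from $Y$ to the graph assembled from the $Z_i$ in the same way.

The next fact is standard; compare \cite{BF}.

\begin{lemma}\label{lem:torsion}
Every element of finite order of $G(X)$ is represented by an automorphism of an
expansion of $X$.
\end{lemma}

\begin{proof}
Let $g$ have order $n$. Choose an expansion $X_0$ on which every power $g^i$ is
represented, say by $X_0\to X_i$, with indices modulo $n$. Then $g$ is
represented by an isomorphism $X_i\to X_{i+1}$ for every $i$. Let $Y$ be the
least common expansion of the $X_i$, and let $Y\to Z$ represent $g$. Since $Y$
expands $X_i$, the graph $Z$ expands $X_{i+1}$. This holds for all $i$, so $Z$
expands $Y$. As $|Z|=|Y|$, we get $Z=Y$.
\end{proof}

\subsection{Finiteness properties}

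A group is of type $F_k$ if it acts freely and cocompactly on a
$(k-1)$-connected CW complex, and of type $F_\infty$ if it is of type $F_k$ for
all $k$. Types $F_1$ and $F_2$ are finite generation and finite presentability.
We use the following facts.
\begin{enumerate}[label=(F\arabic*)]
\item A retract of a group of type $F_k$ is of type $F_k$ \cite{Al}.
\item The class of groups of type $F_\infty$ is closed under extensions,
finite-index overgroups and ascending HNN extensions; see \cite{Ge} and
\cite[Section~2]{HL2}.
\item If a group acts on a contractible complex with finitely many orbits of
cells in each dimension, and all cell stabilizers are of type $F_\infty$, then
the group is of type $F_\infty$ \cite{Br}.
\end{enumerate}

The following is a form of the connectivity argument of \cite{BF}.

\begin{lemma}\label{lem:connectivity}
Consider a finite indexed family of nonempty sets, each with at most $m$
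elements. Let $\Delta$ be the simplicial complex whose simplices are the
subfamilies of pairwise disjoint members. If $k\ge-1$ and the family has more
than $2m(k+1)$ pairwise disjoint members, then $\Delta$ is $k$-connected.
\end{lemma}

\begin{proof}
For $k=-1$ the assertion is that $\Delta$ is nonempty. Let $k\ge0$, and fix a
member $A$. The subcomplex spanned by $A$ and the members disjoint from $A$ is
a cone. Add the other members one at a time. When $A'$ is added, its link is
the complex of the subfamily of members which are already present and are
disjoint from $A'$. This subfamily contains all members disjoint from
$A\cup A'$, so it has more than $2mk$ pairwise disjoint members. By induction
the link is $(k-1)$-connected. Coning it off preserves $k$-connectivity.
\end{proof}

\section{Conjugating into $T$ by a transducer}\label{sec:transducer}

Call a replacement system \emph{linear} if every $R_c$ is a directed path from
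$\iota$ to $\tau$. Such a system is a substitution $c\mapsto r(c)$, where
$r(c)$ is a word of length at least two in the colors. Let $W$ be a directed
cycle with empty boundary which spells a word $w$ of length at least two.

Define a transducer whose states are the colors and an initial state $*$, and
put $r(*)=w$. In a state $c$ with $|r(c)|=m$, the admissible inputs are the $m$
positions of $r(c)$. On reading the $i$-th position, the transducer outputs the
$i$-th word of the complete prefix code
\[
        0,\quad 10,\quad\dots,\quad 1^{m-2}0,\quad 1^{m-1},
\]
and moves to the $i$-th letter of $r(c)$. Let $\psi\colon C(W)\to\Cb$ be the
map computed from the initial state.

Following the geometric construction of \cite[Section~5]{Go1}, we also form a
tree-automaton $\mathcal A$. At each state $c$ attach the binary tree of the
above code, and identify its $i$-th leaf with the $i$-th letter of $r(c)$.

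\begin{proposition}\label{prop:transducer}
The map $\psi$ is a homeomorphism, and $\psi^{-1}G(W)\psi$ is the subgroup of
$T$ accepted by $\mathcal A$.
\end{proposition}

\begin{proof}
Let $\psi_c$ be the map computed from the state $c$. The outputs at each state
form a complete prefix code of nonempty words, so every infinite binary word
can be parsed in exactly one way. Hence $\psi$ and all the $\psi_c$ are
order-preserving homeomorphisms onto $\Cb$. If $e$ is a cell of color $c$, and
$O(e)$ is the word output on reading its address, then
\[
        \psi(e\omega)=O(e)\,\psi_c(\omega).
\]
For the edges $e_1,\dots,e_k$ of an expansion, listed in order, the words
$O(e_1)<\dots<O(e_k)$ form a complete prefix code. The words which lead to the
state $c$ in $\mathcal A$ are exactly the words $O(e)$ with $e$ a cell of color
$c$.

An isomorphism between expansions of $W$ has the form $e_i\mapsto e'_{i+j}$ and
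preserves colors. By the displayed formula, and since each $\psi_c$ is onto,
the conjugate of the corresponding rearrangement has the branch pairs
$O(e_i)\to O(e'_{i+j})$. So it lies in $T$ and is accepted by $\mathcal A$.

Conversely, take an accepted diagram. Refine each branch pair, on both sides
alike, until all its words lead to colors. The two prefix codes then come from
expansions of $W$. The diagram matches their edges preserving colors and cyclic
order, so it is an isomorphism of cycles.
\end{proof}

\section{Simplicity and finiteness criteria}\label{sec:criteria}

\subsection{Systems of regions}

\begin{definition}\label{def:regions}
Let $G$ be a group of homeomorphisms of a Cantor space $C$. Consider a
$G$-invariant family of nonempty proper clopen sets, called \emph{regions},
which is closed under complements and has a member inside every nonempty open
set. It is a \emph{system of regions} if the following hold.
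\begin{enumerate}[label=\textup{(R\arabic*)}]
\item For any regions $B,D$ there are a region $E\supseteq B$ and an element
$c\in G_E$ with $c(B)\subseteq D$.
\item The subgroups $G_B$, where $B$ is a region, generate $G$.
\end{enumerate}
\end{definition}

When verifying (R1) we may shrink $D$, and so assume that $B\cup D\ne C$.

Part (2) of the next proposition is the argument of \cite{Hi,Ep}. Part (3) is
in the spirit of \cite{BEH}.

\begin{proposition}\label{prop:regions}
Suppose that $G$ has a system of regions.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For every $g\in G$ and every region $B$, some element of $G'$ agrees with
$g$ on $B$. Consequently $G=G_BG'$ for every region $B$.
\item The group $G'$ is nontrivial and simple.
\item If $G$ is finitely generated, then so is $G'$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $s\in G_D$, choose $c$ with $c(D)\subseteq C\setminus B$. Then
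$(s^{-1})^cs\in G'$ agrees with $s$ on $B$. A general $g$ is a product of such
elements $s$, and we apply this to each factor and to the successive images of
$B$. For the last assertion, apply the first to $C\setminus B$.

(2) By (1) and (R1), the group $G'$ can move any region into any other. In
particular it is nontrivial. Let $1\ne N\trianglelefteq G'$. Choose $n\in N$
and a region $B$ with $n(B)\cap B=\emptyset$. For $a,b\in G'\cap G_B$, the
element $a^n$ commutes with $a$ and $b$, so
\[
        [a^{-1},b]=[[a,n],b]\in N .
\]
Thus $N$ contains the derived subgroup of $G'\cap G_B$.

Choose pairwise disjoint regions $B_0,B_1,B_2\subseteq B$, and elements
$c_1,c_2$ with $c_i(B_0)\subseteq B_i$. For $a,b\in G_{B_0}$, the elements
$a(a^{-1})^{c_1}$ and $b(b^{-1})^{c_2}$ lie in $G'\cap G_B$ and have commutator
$[a,b]$. So $(G_{B_0})'\le N$. Conjugating in $G'$, we get $(G_D)'\le N$ for
every region $D$.

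Let $M\le N$ be the subgroup generated by all the $(G_D)'$. It is normal in
$G$. Given regions $B,D$, take $E$ and $c$ as in (R1). For $s\in G_B$ we have
$s^c\in G_D$ and $[s,c]\in(G_E)'\le M$. Hence all the groups $G_B$ have the
same image in $G/M$. This image is abelian, and by (R2) it is all of $G/M$.
Therefore $G'\le M\le N$.

(3) By (R2), $G$ has a finite symmetric generating set $s_1,\dots,s_k$ with
$s_i\in G_{B_i}$ for regions $B_i$. Choose pairwise disjoint regions
$D_1,\dots,D_m$ such that each $C\setminus B_i$ contains at least two of them.
Choose $c_{ij}$ with $c_{ij}(B_i)\subseteq D_j$, and let $K\le G'$ be generated
by the elements
\[
        k_{ij}=(s_i^{-1})^{c_{ij}}\,s_i .
\]
The group $K$ is nontrivial, since $k_{ij}\ne1$ when $s_i\ne1$ and
$D_j\cap B_i=\emptyset$. The element $k_{ij}$ is supported in $B_i\cup D_j$,
and some $D_{j'}$ is disjoint from this set. For every $l$, the first factor of
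$k_{lj'}$ therefore commutes with $k_{ij}$, and
$k_{ij}^{\,s_l}=k_{ij}^{\,k_{lj'}}\in K$. So $K$ is normal in $G$, and $K=G'$
by (2).
\end{proof}

\subsection{Reductions and type $F_k$}

Fix a replacement system. A \emph{reduction} is a rearrangement
$\mu\colon P\to Q$ with $|Q|<|P|$. An \emph{occurrence} of $P$ in a graph $Y$
is a map $P\to Y$ which preserves directions and colors, is injective on edges,
and satisfies the following condition. Each non-boundary vertex of $P$ is the
only preimage of its image, this image is not a boundary vertex of $Y$, and all
edges of $Y$ at it come from $P$. Replacing an occurrence of $P$ by $Q$ gives a
graph $Y'$ and, by gluing, a rearrangement $Y\to Y'$. In the same way an
occurrence of $Q$ can be replaced by $P$. Occurrences without common edges can
be replaced independently.

Let $\mathcal M$ be a finite set of reductions which includes, for each color
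$c$, the canonical rearrangement from $R_c$ to an edge of color $c$. Let
$\Delta(Y)$ be the following simplicial complex. A vertex is a reduction in
$\mathcal M$ together with an occurrence of its domain in $Y$. A set of
vertices spans a simplex if the occurrences are pairwise edge-disjoint.

\begin{proposition}\label{prop:finiteness}
Let $\mathcal Y$ be a class of graphs which is closed under applying the
reductions in $\mathcal M$ and their inverses. Suppose that no graph in
$\mathcal Y$ has a nontrivial automorphism, and that $\Delta(Y)$ is
$(k-1)$-connected for all $Y\in\mathcal Y$ with $|Y|$ sufficiently large. Then
$G(X)$ is of type $F_k$ for every $X\in\mathcal Y$.
\end{proposition}

\begin{proof}
We build a cube complex whose vertices are the isomorphism classes in
$\mathcal Y$. For each vertex $Y$ and each simplex of $\Delta(Y)$ with $j$
vertices there is a $j$-cube. Its vertices are obtained from $Y$ by applying
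subsets of these $j$ reductions. Isomorphic graphs in $\mathcal Y$ are
isomorphic in a unique way, so the faces of each cube are well defined. Let
$\Sigma$ be the component of $X$.

A corner of a cube at $Y$ is the same thing as a set of pairwise edge-disjoint
occurrences in $Y$, each of the domain or of the range of a specified member of
$\mathcal M$. Hence all vertex links are finite flag simplicial complexes. By
Gromov's criterion, which needs no bound on the dimension
\cite[Appendix~B]{Le}, the universal cover $\widetilde\Sigma$ is CAT(0) and
hence contractible.

The function $Y\mapsto|Y|$ extends affinely over the cubes and is nonconstant
on each edge. Its sublevel complexes in $\Sigma$ are finite, and the descending
link of $Y$ is $\Delta(Y)$. By the Morse lemma \cite{BB}, a sufficiently high
sublevel complex of $\widetilde\Sigma$ is $(k-1)$-connected. So
$\pi_1(\Sigma,X)$ is of type $F_k$. By (F1), it remains to show that $G(X)$ is
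a retract of this group.

Each edge of $\Sigma$ carries a rearrangement, and the rearrangements around a
square compose to the identity. This gives a homomorphism
$\rho\colon\pi_1(\Sigma,X)\to G(X)$.

For an expansion $X_1$ of $X$, expanding one edge at a time gives a path
$\gamma(X_1)$ from $X$ to $X_1$ in $\Sigma$. Two orders of expansion differ by
repeatedly interchanging consecutive expansions of edges which are present at
the same time. Each interchange is a homotopy across a square, so $\gamma(X_1)$
is well defined up to homotopy. If $g\in G(X)$ is represented by
$\phi\colon X_1\to X_2$, then $\gamma(X_1)\gamma(X_2)^{-1}$ is a loop.
Expanding an edge $e$ of $X_1$ and the edge $\phi(e)$ of $X_2$ inserts into
this loop an edge followed by its reverse. So the class $\sigma(g)$ of the loop
depends only on $g$. Choosing representatives $X_1\to X_2\to X_3$ for two
elements shows that $\sigma$ is a homomorphism. Finally,
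$\rho(\sigma(g))=g$.
\end{proof}

\section{A left-orderable simple subgroup of $T$}\label{sec:LO}

Consider the linear replacement system
\[
        a\longmapsto aba,\qquad b\longmapsto abbba,
\]
and let $W$ be the cycle spelling $aba$. In the automaton of
Section~\ref{sec:transducer}, the initial state has the same transitions as
$a$, and the states $a\cdot1$ and $b\cdot111$ have the same transitions.
Identifying states with the same transitions does not change the accepted
group, as one sees by refining each branch pair once. These two identifications
give the automaton of Theorem~\ref{thm:LO-intro}. By
Proposition~\ref{prop:transducer}, we may therefore identify $H$ with $G(W)$.
The vertices of the expansions of $W$ become a dense subset of the circle
$\R/\Z$.

\subsection{Weights and lifts}

Put $\wt(a)=1$ and $\wt(b)=-1$, and extend additively to words. The rules
preserve weight. We regard a nonempty word as a directed path whose boundary
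consists of its two ends.

\begin{lemma}\label{lem:weights}
Two nonempty words are equivalent if and only if they have the same weight.
\end{lemma}

\begin{proof}
Necessity is clear. We have $aba\sim a$, and hence
\[
        ab\cdot b\sim ab\cdot abbba\sim abbba\sim b,
        \qquad
        b\cdot ba\sim abbba\cdot ba\sim abbba\sim b .
\]
So, up to equivalence, $ab$ is a left identity and $ba$ is a right identity.
Then $ab\sim ab\cdot ba\sim ba$ is a two-sided identity. Every nonempty word is
therefore equivalent to $ab$, to a power of $a$, or to a power of $b$.
\end{proof}

An \emph{arc} is the part of the circle between two distinct vertices, or the
corresponding clopen subset of $C(W)$. Its weight is well defined. By
Lemma~\ref{lem:weights}, every arc is equivalent to a product of three nonempty
words, the first two of which have any prescribed weights. Consequently,
\begin{equation}\label{eq:subdivide}
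\text{every arc splits into three arcs, the first two having prescribed weights.}
\end{equation}

Let $\widetilde V\subseteq\R$ be the preimage of the set of vertices. Choose
$\ell\colon\widetilde V\to\Z$ such that, for $x<y$, the weight of the path from
$x$ to $y$ is $\ell(y)-\ell(x)$. Then $\ell(x+1)=\ell(x)+1$. By
\eqref{eq:subdivide}, every level set of $\ell$ is dense in $\R$.

\begin{lemma}\label{lem:lift}
Every $h\in H$ has a unique lift $\widetilde h\in\Homeo_+(\R)$ which preserves
$\ell$. The map $h\mapsto\widetilde h$ is an injective homomorphism, so $H$ is
left-orderable.
\end{lemma}

\begin{proof}
Any lift of $h$ preserves weights of paths, so it changes $\ell$ by a constant.
Composing it with the unit translation adds $1$ to this constant. This gives
existence and uniqueness, and uniqueness gives the homomorphism property.
Finally, every subgroup of $\Homeo_+(\R)$ is left-orderable.
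\end{proof}

\subsection{Simplicity and finite generation}

\begin{lemma}\label{lem:arcs}
The arcs form a system of regions for $H$, and $H$ is transitive on the
vertices.
\end{lemma}

\begin{proof}
Only (R1), (R2) and transitivity require proof. Let $B,D$ be arcs with
$B\cup D\ne C(W)$, and choose an arc $E$ which contains both in its interior.
Write $E=A_1BA_2$ as a concatenation of arcs. By \eqref{eq:subdivide} there is
an arc $B'\subseteq D$ such that $E=A_1'B'A_2'$, with $\wt(A_1')=\wt(A_1)$ and
$\wt(B')=\wt(B)$. Then also $\wt(A_2')=\wt(A_2)$. Gluing three rearrangements
from Lemma~\ref{lem:weights} gives an element of $H_E$ which maps $B$ to $B'$.
This proves (R1).

Let $H^*$ be the subgroup generated by the $H_E$, where $E$ is an arc. If $A$
is an arc of weight zero, choose an arc $E=A_1AA_2$. Since $A_1\sim A_1A$ and
$AA_2\sim A_2$, some element of $H_E$ maps the first end of $A$ to the second.
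Any two vertices have lifts with the same value of $\ell$. As that level set is
dense, the lifts can be joined within it by a monotone sequence with steps
shorter than $1$. Each step is an arc of weight zero. So $H^*$ is transitive on
the vertices.

It remains to show that $H^*$ contains every $h\in H$ which fixes a vertex $v$.
Choose an arc $B$ which misses $v$, and an arc $E$ which misses $v$ and
contains $B$ and $h(B)$ in its interior. Write
$E=A_1BA_2=A_1'\,h(B)\,A_2'$. The paths from $v$ to $B$ and from $v$ to $h(B)$
have the same weight, so $A_1\sim A_1'$, and then $A_2\sim A_2'$. Hence some
$g\in H_E$ agrees with $h$ on $B$. Now $hg^{-1}$ is supported in the arc
complementary to $B$, so $h\in H^*$.
\end{proof}

\begin{lemma}\label{lem:Hfg}
The group $H$ is finitely generated.
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the class of directed cycles of weight $1$. An automorphism
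of such a cycle is a rotation. It is trivial, since a word of weight $1$ is not
a proper power. Let $\mathcal M$ consist of the two canonical reductions and,
for each three-letter word containing both letters, a rearrangement to the
single letter of the same weight. These exist by Lemma~\ref{lem:weights}.

Let $Y\in\mathcal Y$ with $|Y|\ge20$, and delete nine consecutive edges. The
remaining path contains both letters, since otherwise $|\wt(Y)|\ge11-9=2$. So
it contains the domain of a reduction. Two occurrences with a common edge lie
within nine consecutive edges, and hence some occurrence is disjoint from both.
Thus $\Delta(Y)$ is nonempty and connected, and
Proposition~\ref{prop:finiteness} applies with $k=1$.
\end{proof}

\begin{theorem}\label{thm:LO}
The subgroup $H'\le T$ is infinite, finitely generated, simple and
left-orderable, and it has infinite commutator width.
\end{theorem}

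\begin{proof}
By Lemmas~\ref{lem:arcs} and~\ref{lem:Hfg} and Proposition~\ref{prop:regions},
the group $H'$ is nontrivial, simple and finitely generated. By
Lemma~\ref{lem:lift} it is left-orderable, and hence infinite.

Choose $x,y\in\widetilde V$ with $\ell(x)=\ell(y)$ and $y>x+1$. By
Lemma~\ref{lem:arcs} and Proposition~\ref{prop:regions}(1), some $h\in H'$ maps
the vertex below $x$ to the vertex below $y$. Then $\widetilde h(x)=y$, so the
translation number of $\widetilde h$ is at least $1$. On lifts of circle
homeomorphisms, the translation number is a homogeneous quasimorphism. It is
therefore bounded on products of a bounded number of commutators, and the
commutator lengths of the powers of $h$ are unbounded.
\end{proof}

\section{A torsion-free simple subgroup of type $F_\infty$}\label{sec:tree}

\subsection{The replacement system}

We use five colors $u_1,u_2,u_3,z,t$, with indices read modulo $3$. The
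terminal end of a $u_k$-edge is called \emph{positive}. Both ends of a $z$-edge
and the initial end of a $t$-edge are called \emph{negative}.

\begin{definition}
A \emph{piece} is a graph which is a tree and in which every vertex is of one
of the following types.
\begin{itemize}
\item A \emph{fork} has exactly three edges. They leave it and are colored
$u_1,u_2,u_3$.
\item A \emph{joint} has exactly two edge-ends, one positive and one negative.
\item A \emph{tip} has exactly one edge, an incoming $t$-edge.
\item A \emph{boundary vertex} has exactly one edge-end, which is positive or
negative. This is the \emph{sign} of the vertex.
\end{itemize}
The boundary list of the piece consists of the vertices of the last type. A
piece with one boundary vertex is a \emph{branch}.
\end{definition}

We write concatenation from left to right, and a bar denotes reversal. For
$\{j,k,l\}=\{1,2,3\}$, let $p_{jk}$ be the path $\bar u_ju_k$ with the path
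$u_lt$ attached at its middle vertex. This is a piece with two positive
boundary vertices, and $\overline{p_{jk}}=p_{kj}$. Put $q_k=p_{k,k+1}$. The
replacement system is
\begin{equation}\label{eq:rules}
        R_{u_k}=u_k\,z\,q_k,\qquad
        R_z=\bar z\,q_1\,z,\qquad
        R_t=z\,q_1\,t .
\end{equation}
Each of these graphs has six edges; see Figure~\ref{fig:rule}.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[>=Stealth,thick,
  fork/.style={circle,fill,inner sep=1.8pt},
  joint/.style={circle,draw,inner sep=1.6pt},
  tip/.style={rectangle,fill,inner sep=2pt}]
\node (a) at (0,0) {$\iota$};
\node[joint] (b) at (1.7,0) {};
\node[fork]  (c) at (3.4,0) {};
\node[joint] (d) at (5.1,0) {};
\node (e) at (6.8,0) {$\tau$};
\node[joint] (f) at (3.4,-1) {};
\node[tip]   (g) at (3.4,-2) {};
\draw[->] (b) -- node[above] {$z$} (a);
\draw[->] (c) -- node[above] {$u_1$} (b);
\draw[->] (c) -- node[above] {$u_2$} (d);
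\draw[->] (d) -- node[above] {$z$} (e);
\draw[->] (c) -- node[right] {$u_3$} (f);
\draw[->] (f) -- node[right] {$t$} (g);
\end{tikzpicture}
\caption{The graph $R_z$, with one fork, three joints and one tip.}
\label{fig:rule}
\end{figure}

There are four kinds of edge-ends: positive ends, negative ends, the initial
end of $u_k$ for a given $k$, and the terminal end of $t$. Each rule preserves
the kind of the end at $\iota$ and at $\tau$. Hence expanding an edge of a
piece, or undoing such an expansion, gives a piece with the same boundary
signs.

Let $X$ be the piece with one fork, three tips and empty boundary. We put
\[
        G=G(X),\qquad S=G'.
\]

\begin{lemma}\label{lem:rigid}
A piece has no nontrivial automorphism. Consequently $G$ is torsion-free.
\end{lemma}

\begin{proof}
An automorphism of a finite tree fixes a vertex or inverts an edge. Edges are
directed, so it fixes a vertex. At every vertex of a piece the incident edges
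have different colors. Hence an automorphism which fixes a vertex fixes its
neighbors, and so it is the identity. The second assertion follows from
Lemma~\ref{lem:torsion}.
\end{proof}

\begin{lemma}\label{lem:embedding}
The group $G$ embeds in $T$.
\end{lemma}

\begin{proof}
Walk around an expansion of $X$ as follows. Go straight on at a joint, turn
back at a tip, and on reaching a fork along $\bar u_k$ leave it along
$u_{k+1}$. This is the boundary walk of a planar tree, so it is a single cycle
which traverses each edge once in each direction. We call the two traversals of
an edge of color $c$ its \emph{sides}, and color them $c$ and $\bar c$. The
walk around $X$ is the cycle $W_X$ spelling
\[
        u_1t\bar t\bar u_1\;u_2t\bar t\bar u_2\;u_3t\bar t\bar u_3 .
\]
By \eqref{eq:rules}, expanding an edge changes the walk by substituting for its
two sides as follows:
\[
\begin{array}{l@{\qquad}l}
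u_k\mapsto u_k\,z\,\bar u_k\,u_{k+1}, &
\bar u_k\mapsto\bar u_{k+1}\,u_{k+2}\,t\,\bar t\,\bar u_{k+2}\,u_k\,\bar z\,\bar u_k,\\[1mm]
z\mapsto\bar z\,\bar u_1\,u_2\,z, &
\bar z\mapsto\bar z\,\bar u_2\,u_3\,t\,\bar t\,\bar u_3\,u_1\,z,\\[1mm]
t\mapsto z\,\bar u_1\,u_2\,t, &
\bar t\mapsto\bar t\,\bar u_2\,u_3\,t\,\bar t\,\bar u_3\,u_1\,\bar z .
\end{array}
\]
This is a linear replacement system with ten colors, and the walk around an
expansion of $X$ is an expansion of $W_X$.

The walk is defined by colors and directions alone. So an isomorphism between
expansions of $X$ induces an isomorphism between their walks, compatibly with
further expansion. This gives a homomorphism $G\to G(W_X)$. The address of a
side determines the address of its edge. Hence an element of the kernel fixes
every edge of an expansion on which it is represented, and is trivial. Finally,
the transducer of Proposition~\ref{prop:transducer} conjugates $G(W_X)$ into
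$T$.
\end{proof}

\subsection{Equivalence of pieces}

\begin{lemma}\label{lem:homogeneity}
Two pieces with the same list of boundary signs, of length one or two, are
equivalent.
\end{lemma}

\begin{proof}
We first treat \emph{alternating words}, in which letters from $\{z,\bar z\}$
alternate with letters $p_{jk}$. Equivalence is preserved by concatenation and
by reversal.

Let $p=p_{jk}$. Expanding its edge $u_k$ gives $p\sim p\,z\,q_k$. In
particular, $q_i\sim q_i\,z\,q_{i+1}$ for every $i$. If $p\sim p\,z\,q_i$, then
\[
        p\,z\,q_{i+1}\sim p\,z\,q_i\,z\,q_{i+1}\sim p\,z\,q_i\sim p .
\]
Hence, for all six letters $p$ and all $i$,
\begin{equation}\label{eq:absorb}
        p\,z\,q_i\sim p
        \qquad\text{and}\qquad
        \bar q_i\,\bar z\,p\sim p,
\end{equation}
where the second relation is obtained from the first by reversal.

The rule for $z$ and its reversal give $z\sim\bar z\,q_1z$ and
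$\bar z\sim\bar z\,\bar q_1z$. Using \eqref{eq:absorb} with $p=\bar q_1$, we
get
\[
        z\sim\bar z\,q_1\,z
         \sim\bar z\,(\bar q_1\,z\,q_1)\,z
         \sim\bar z\,\bar q_1\,z
         \sim\bar z .
\]
Therefore, for all $i$ and $j$,
\[
        \bar q_i\sim\bar q_i\,z\,q_j\sim\bar q_i\,\bar z\,q_j\sim q_j .
\]
So all six letters $p_{jk}$ are equivalent to $q=q_1$, and we have $qzq\sim q$
and $zqz\sim z$. It follows that every nonempty alternating word is equivalent
to one of $z$, $q$, $zq$, $qz$. These four pieces have different lists of
signs.

Next we show, by induction on the number of edges, that a negative branch is
equivalent to $t$ and a positive branch to $qt$. Choose a path from the
boundary vertex to a tip. At each fork on this path, the third edge is followed
by a smaller negative branch, which we may replace by $t$. The result has the
form $wt$, where $w$ is empty or is an alternating word ending in a letter
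$p_{jk}$. If the branch is positive, then $w\sim q$. If it is negative, then
$w$ is empty or $w\sim zq$, and $zqt\sim t$ by the rule for $t$.

Finally, in a piece with two boundary vertices, consider the path between them.
Replacing the negative branch at each of its forks by $t$ gives an alternating
word, and the first part of the proof applies.
\end{proof}

By a \emph{joint of $X$} we now mean a joint of any expansion of $X$. Cutting
at a joint gives two branches of opposite signs. We call these, and the
corresponding clopen subsets of $C(X)$, the \emph{branches of $X$}. Elements of
$G$ permute them and preserve their signs. For a branch $B$ of $X$ we have
$G_B=G(B)$.

\begin{lemma}\label{lem:branches}
The branches of $X$ form a system of regions for $G$. Hence $S$ is nontrivial
and simple, and $G=G_BS$ for every branch $B$.
\end{lemma}

\begin{proof}
The family is invariant and closed under complements. Every $R_c$ contains a
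$t$-edge, which is a negative branch, and $R_t$ contains the positive branch
$q_1t$. So every nonempty open set contains branches of both signs.

Let $B,D$ be branches of the same sign with $B\cup D\ne C(X)$. Taking the
complement of a small branch, choose a branch $E$ which properly contains both.
Then $E$ is glued from $B$ and a piece $A$ with two boundary vertices, and also
from $D$ and a piece $A'$ with the same boundary signs as $A$. By
Lemma~\ref{lem:homogeneity}, $A\sim A'$. Hence \emph{every rearrangement
$B\to D$ extends to an element of $G_E$}.

Since $B\sim D$ by Lemma~\ref{lem:homogeneity}, this proves (R1). For (R2), let
$g\in G$, and choose a branch $B$ so small that $B\cup g(B)\ne C(X)$. Then
$g|_B$ extends to an element $h$ of some $G_E$, and $gh^{-1}$ is supported in
the branch complementary to $B$. The last assertion follows from
Proposition~\ref{prop:regions}.
\end{proof}

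\subsection{Finiteness properties of pieces}

\begin{lemma}\label{lem:pieces}
For every piece $P$, the group $G(P)$ is of type $F_\infty$. For every $b$,
there are only finitely many equivalence classes of pieces with $b$ boundary
vertices.
\end{lemma}

\begin{proof}
Let $\mathcal M$ consist of the canonical reductions, together with one
rearrangement of each of the forms
\[
        z'\,p_{jk}\,z''\longrightarrow z,
        \qquad
        z'\,p_{jk}\,t\longrightarrow t
        \qquad(z',z''\in\{z,\bar z\}).
\]
These exist by Lemma~\ref{lem:homogeneity}. Every domain has six edges. The
class $\mathcal Y$ of pieces with $b$ boundary vertices is closed under these
reductions and their inverses, since they preserve the kinds of the edge-ends
at their boundary vertices. By Lemma~\ref{lem:rigid}, no member of $\mathcal Y$
has a nontrivial automorphism.

Let $Y\in\mathcal Y$ have $n\ge2$ forks. It has $3n$ edges with colors $u_k$,
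and each of its other edges follows one of these at a joint. So $|Y|\le6n$, and
$n$ tends to infinity with $|Y|$. The tree $Y$ has $n+2$ leaves, and hence
$n+2-b$ tips. Each tip is joined to a fork by a path $u_kt$, and each fork is
joined in this way to at most two tips. At most $b$ forks are adjacent to a
boundary vertex. So at least $(n+2-b)/2-b$ forks are joined to a tip and are
adjacent to three joints.

At each such fork, its three edges and the three edges which follow them form
an occurrence of $z'p_{jk}z''$ or of $z'p_{jk}t$. Occurrences at different
forks can share only a $z$-edge, so each of them overlaps at most two others.
Thus at least a third of them are pairwise edge-disjoint.

By Lemma~\ref{lem:connectivity}, the connectivity of $\Delta(Y)$ tends to
infinity with $|Y|$. Proposition~\ref{prop:finiteness} now gives the first
assertion. Moreover, every sufficiently large $Y\in\mathcal Y$ admits a
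reduction. So each equivalence class has a representative of bounded size,
which gives the second assertion.
\end{proof}

\subsection{Passing to the derived subgroup}

\begin{lemma}\label{lem:hnn}
For every branch $B$ of $X$, the group $S\cap G_B$ is of type $F_\infty$.
\end{lemma}

\begin{proof}
Let $v$ be the boundary vertex of $B$, and let
$e_0\supset e_1\supset\cdots$ be the cells of $B$ which have $v$ as an
endpoint. Each $g\in G_B$ maps $e_i$ to $e_{i-\lambda(g)}$ by a prefix
replacement for all large $i$, where $\lambda\colon G_B\to\Z$ is a
homomorphism. The kernel of $\lambda$ consists of the elements which are
trivial on some $e_i$.

Every $R_c$ has a joint on the path from $\iota$ to $\tau$. So for each $i$ we
can cut $B$ at a joint inside $e_i$, and write $B=N\sqcup D$. Here
$N\subseteq e_i$ is a piece with two boundary vertices, one of which is $v$,
and $D$ is a branch. Note that $N$ contains $e_j$ for all large $j$.

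\emph{Step 1: there is $f\in S\cap G_B$ with $\lambda(f)>0$.} Choose $i<j$ such
that $e_i$ and $e_j$ have the same color and have $v$ as the same end. Write
$B=N\sqcup D$ with $N\subseteq e_i$. The prefix replacement $e_i\to e_j$ maps
$N$ to a piece $N'$, and $B=N'\sqcup D'$ for a branch $D'$ of the same sign as
$D$. By Lemma~\ref{lem:homogeneity}, the map $N\to N'$ extends to some
$g\in G_B$. Then $\lambda(g)=i-j<0$. Since $G=G_DS$ and $\lambda$ vanishes on
$G_D$, we can multiply $g^{-1}$ by an element of $G_D$ to obtain $f$.

\emph{Step 2: an exhaustion of $\ker\lambda$.} Choose $i$ so large that
$f^{-1}$ maps $e_i$ to $e_{i+\lambda(f)}$ by a prefix replacement, and choose a
new decomposition $B=N\sqcup D$ with $N\subseteq e_i$. After replacing $f$ by a
power, we have $f^{-1}(N)\subsetneq N$. The sets $f^{-k}(N)$ shrink to the
point $\bigcap_je_j$. So the branches $D_k=f^{-k}(D)$ increase strictly, and
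\[
        \ker\lambda=\bigcup_{k\ge0}G_{D_k}.
\]

\emph{Step 3: a base group.} By Lemma~\ref{lem:pieces}, the abelian group $G/S$
is finitely generated. By Lemma~\ref{lem:branches}, each of its generators can
be represented by an element supported in any given branch. Choose such
representatives with pairwise disjoint supports in $D_1\setminus D$. They
generate a finitely generated abelian group $Z$, which commutes with $G_D$ and
maps onto $G/S$. Put
\[
        K=S\cap(G_D\times Z).
\]
The projection $K\to G_D$ is onto, and its kernel $S\cap Z$ is finitely
generated and abelian. By Lemma~\ref{lem:pieces} and (F2), $K$ is of type
$F_\infty$.

\emph{Step 4: the HNN extension.} We have $S\cap G_D\le K\le S\cap G_{D_1}$.
Since $f(D_1)=D$, it follows that $K^f\le S\cap G_D\le K$. By Step~2,
\[
        \bigcup_{k\ge0}K^{f^{-k}}=S\cap\ker\lambda .
\]
As $\lambda(f)\ne0$, the group
$\langle K,f\rangle=(S\cap\ker\lambda)\rtimes\langle f\rangle$ is an ascending
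HNN extension of $K$, and it has finite index in $S\cap G_B$. The lemma follows
from (F2).
\end{proof}

We are now ready to prove the main theorem.

\begin{theorem}\label{thm:main}
The group $S$ is infinite, simple, torsion-free and of type $F_\infty$, and it
embeds in Thompson's group $T$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:rigid}, \ref{lem:embedding} and~\ref{lem:branches}, the
group $S$ is nontrivial, torsion-free and simple, and it embeds in $T$. In
particular it is infinite. We apply (F3) to the action of $S$ on the full
simplex whose vertices are the joints of $X$. This complex is contractible.

Let $J$ be an ordered tuple of $k\ge1$ distinct joints. Cutting at $J$ gives
pieces $P_0,\dots,P_k$. Their boundary vertices are labelled by the positions
in $J$, and each piece has at most $k$ of them. At least one piece, say $P_0$,
is a branch.

If the pieces of two tuples can be matched by equivalences which respect these
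labels, then gluing gives an element of $G$ which maps one tuple to the other.
By Lemma~\ref{lem:pieces}, $G$ therefore has finitely many orbits of such
tuples. Since $G=G_{P_0}S$ and $G_{P_0}$ fixes $J$, the $S$-orbit of $J$ equals
its $G$-orbit. So $S$ has finitely many orbits of simplices in each dimension.

An element which fixes a joint preserves both branches at that joint, since
they have opposite signs. Hence the pointwise stabilizer of $J$ in $G$ is
$G(P_0)\times\dots\times G(P_k)$. Let $S_J$ be its intersection with $S$. Using
$G=G_{P_0}S$ once more, we obtain an exact sequence
\[
        1\longrightarrow S\cap G_{P_0}\longrightarrow S_J
        \longrightarrow G(P_1)\times\dots\times G(P_k)\longrightarrow1 .
\]
By Lemmas~\ref{lem:hnn} and~\ref{lem:pieces} and by (F2), the group $S_J$ is of
type $F_\infty$. It has finite index in the stabilizer of the simplex spanned
by $J$, so that stabilizer is of type $F_\infty$ as well. By (F3), $S$ is of
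type $F_\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} J.~M. Alonso, \emph{Finiteness conditions on groups and
quasi-isometries}, J. Pure Appl. Algebra 95 (1994).

\bibitem{BF} J. Belk and B. Forrest, \emph{Rearrangement groups of fractals},
Trans. Amer. Math. Soc. 372 (2019).

\bibitem{BB} M. Bestvina and N. Brady, \emph{Morse theory and finiteness
properties of groups}, Invent. Math. 129 (1997).

\bibitem{BEH} C. Bleak, L. Elliott and J. Hyde, \emph{Sufficient conditions for
a group of homeomorphisms of the Cantor set to be $2$-generated}, J. Inst.
Math. Jussieu (2024).

\bibitem{BDPR} C. Bodart, D. D'Angeli, D. Perego and E. Rodaro, \emph{A
graph-theoretical characterisation of subgroups of Thompson's group $V$},
arXiv:2608.02111.

\bibitem{Br} K.~S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl.
Algebra 44 (1987).

\bibitem{BM} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ.
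Math. IH\'ES 92 (2000).

\bibitem{CFP} J.~W. Cannon, W.~J. Floyd and W.~R. Parry, \emph{Introductory
notes on Richard Thompson's groups}, Enseign. Math. 42 (1996).

\bibitem{DMW} B. Duchesne, N. Monod and P. Wesolek, \emph{Kaleidoscopic groups:
permutation groups constructed from dendrite homeomorphisms}, Fund. Math. 247
(2019).

\bibitem{Ep} D.~B.~A. Epstein, \emph{The simplicity of certain groups of
homeomorphisms}, Compositio Math. 22 (1970).

\bibitem{Fa} D.~S. Farley, \emph{Finiteness and CAT(0) properties of diagram
groups}, Topology 42 (2003).

\bibitem{Ge} R. Geoghegan, \emph{Topological methods in group theory}, Graduate
Texts in Mathematics 243, Springer, 2008.

\bibitem{GhS} \'E. Ghys and V. Sergiescu, \emph{Sur un groupe remarquable de
diff\'eomorphismes du cercle}, Comment. Math. Helv. 62 (1987).

\bibitem{Go1} G. Golan, \emph{Higman--Thompson groups $F_n$ all the way down},
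arXiv:2607.04038.

\bibitem{Go2} G. Golan, \emph{Finiteness properties of closed subgroups of
Thompson's group $F$}, arXiv:2609.14702.

\bibitem{GuS} V. Guba and M. Sapir, \emph{Diagram groups and directed
$2$-complexes: homotopy and homology}, J. Pure Appl. Algebra 205 (2006).

\bibitem{Hi} G. Higman, \emph{On infinite simple permutation groups}, Publ.
Math. Debrecen 3 (1954).

\bibitem{HRRT} D.~F. Holt, S. Rees, C.~E. R\"over and R.~M. Thomas,
\emph{Groups with context-free co-word problem}, J. London Math. Soc. 71
(2005).

\bibitem{HL1} J. Hyde and Y. Lodha, \emph{Finitely generated infinite simple
groups of homeomorphisms of the real line}, Invent. Math. 218 (2019).

\bibitem{HL2} J. Hyde and Y. Lodha, \emph{Finitely presented simple
left-orderable groups in the landscape of Richard Thompson's groups},
arXiv:2302.04805.

\bibitem{HSZ} J. Hyde, R. Skipper and M.~C.~B. Zaremsky, \emph{Action graphs,
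semiconjugacy, and non-embedding in Thompson's group $V$}, arXiv:2605.20564.

\bibitem{Le} I.~J. Leary, \emph{A metric Kan--Thurston theorem}, J. Topol. 6
(2013).

\bibitem{LS} J. Lehnert and P. Schweitzer, \emph{The co-word problem for the
Higman--Thompson group is context-free}, Bull. London Math. Soc. 39 (2007).

\bibitem{MBT} N. Matte Bon and M. Triestino, \emph{Groups of piecewise linear
homeomorphisms of flows}, Compos. Math. 156 (2020).

\bibitem{PT} D. Perego and M. Tarocchi, \emph{Eventually self-similar groups
acting on fractals}, preprint, 2024.

\bibitem{Ta} M. Tarocchi, \emph{On Thompson groups for Wa\.zewski dendrites},
preprint, 2023.

\end{thebibliography}

\end{document}
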